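\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ind}{\mathrm{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{Structure of asymptotic Gibbs measures in the diluted\\ $p$-spin models with arbitrary replica symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that asymptotic Gibbs measures in the diluted $p$-spin models satisfy the M\'ezard-Parisi ansatz whenever the external field is present or the overlap distribution has no atom at zero: all multi-overlaps are exact functions of the overlaps and of one global random parameter. The overlap may take infinitely many values, and no extensive term is added to the Hamiltonian. For a class of models that includes random $K$-sat, the same holds with no condition on the overlap. In the remaining case of the $p$-spin model, we show that a vanishing external field enforces the ansatz along a tree that may be finer than the tree of overlaps.
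\end{abstract}

\section{Introduction and main results}

The solution of the diluted spin glass models proposed by M\'ezard and Parisi \cite{MP} rests on two predictions about the Gibbs measure. The first is that the overlaps are organized as in the Sherrington-Kirkpatrick model, and this follows from the Ghirlanda-Guerra identities \cite{GG,Ultra}. The second, called reproducibility, is that the multi-overlaps are functions of the overlaps. Building on \cite{HEPS,AP}, Panchenko \cite{1RSB} proved reproducibility in the diluted $p$-spin models when the overlap takes two values, provided that the external field is present or the overlap does not vanish. In \cite{rRSB} he treated finitely many values, after adding to the Hamiltonian an extensive term with clauses of all arities.

The M\'ezard-Parisi formula for the free energy was recently proved in \cite{OAI} and in \cite{MPF}. The second paper also contains the strongest structural result known to us. If one adds a diluted random energy model of fixed strength to the Hamiltonian then, for any overlap distribution, reproducibility holds approximately, with an error that vanishes as a discretization of the overlap is refined. The extensive terms in \cite{rRSB,MPF} are harmless for the free energy, but they change the cavity equations, and both proofs rely on the new clauses. Here we prove exact reproducibility, for general overlap distributions, from the cavity equations of the original model. In particular, under our hypotheses this excludes the non-reproducible solutions with continuous replica symmetry breaking whose possibility was raised in \cite{Parisi}.

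Let $p\geq 2$, $\lambda>0$ and $h\in\mathbb R$. Let $\theta$ be a random real function on $\{-1,+1\}^p$ whose law is invariant under permutations of the arguments. The Hamiltonian on $\{-1,+1\}^N$ is
\begin{equation}\label{Ham}
H_N(\sigma)=\sum_{k\leq \pi(\lambda N)}\theta_k(\sigma_{i_{1,k}},\ldots,\sigma_{i_{p,k}})+h\sum_{i\leq N}\sigma_i,
\end{equation}
where $\pi(c)$ denotes a Poisson variable with mean $c$, the $\theta_k$ are copies of $\theta$, the indices are uniform, and all these are independent. In the \emph{diluted $p$-spin model}, $\theta=\beta g\sigma_1\cdots\sigma_p$ with $\beta>0$ and $g$ standard Gaussian. In \emph{random $K$-sat}, $p=K$ and $\theta=-\beta\prod_{j\leq p}(1+J_j\sigma_j)/2$ with independent symmetric signs $J_j$.

\medskip\noindent
\textbf{Asymptotic Gibbs measures.} We describe limits of Gibbs measures by exchangeable random measures \cite{Austin}, which is equivalent to the description in \cite{Pspins,1RSB}. Let $\Gamma$ be a random probability measure on $\Sigma=\{-1,+1\}^{\N}$ whose law is invariant under finite permutations of the sites, and let $(\sigma^\ell)_{\ell\geq1}$ be replicas sampled from it. The law of the array $(\sigma_i^\ell)$ is called the spin law. For a finite set $A$ of replica indices, let
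$$
\sigma_i^A=\prod_{\ell\in A}\sigma_i^\ell,\qquad \M(A)=\lim_{N\to\infty}\frac1N\sum_{i\leq N}\sigma_i^A .
$$
The $\M(A)$ are the multi-overlaps, and $R_{\ell,\ell'}=\M(\{\ell,\ell'\})$ for $\ell\neq\ell'$ are the overlaps. We write $R$ for the array of all overlaps and $R^A$ for its restriction to $A$. We also set $[k]=\{1,\ldots,k\}$, $R^k=R^{[k]}$ and $S^k=(\sigma^\ell)_{\ell\leq k}$. Let $\mu$ be the law of $R_{1,2}$. We call $\Gamma$ an \emph{asymptotic Gibbs measure} if it has the following two properties.

\begin{enumerate}
\item[(GG)] For every $k\geq1$, the law of $R_{1,k+1}$ given $S^k$ is $k^{-1}\bigl(\mu+\sum_{\ell=2}^k\delta_{R_{1,\ell}}\bigr)$.
\item[(CE)] Fix distinct sites $i_{j,k}$ and, with new disorder independent of $\Gamma$, form the probability measure on $\{-1,+1\}\times\Sigma$ proportional to
$$
\exp\Bigl(h\eps+\sum_{k\leq\pi(\lambda p)}\theta_k(\eps,\sigma_{i_{2,k}},\ldots,\sigma_{i_{p,k}})\Bigr)\,\Gamma(d\sigma).
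$$
Erase the sites used in the clauses and list $\eps$ as the first site. The resulting random measure has the same law as $\Gamma$.
\end{enumerate}
These are the Ghirlanda-Guerra identities in the form of \cite{HEPS} and the cavity equations of \cite{Pspins} with one cavity coordinate. If $\e\max|\theta|^2<\infty$, one can add to (\ref{Ham}) a perturbation that changes the free energy per spin by $o(1)$ and for which every limiting spin law satisfies (GG) and (CE); see Section 2 of \cite{1RSB} and, for the details, \cite{Note}. By (GG), the overlaps are nonnegative and ultrametric, that is, $R_{2,3}\geq\min(R_{1,2},R_{1,3})$ almost surely \cite{Ultra,SK}.

\medskip\noindent
\textbf{The M\'ezard-Parisi ansatz.} An \emph{$r$-step law} is a spin law generated as follows. Sample leaves $\alpha^\ell\in\N^r$ from a Ruelle probability cascade with parameters $0<\zeta_0<\cdots<\zeta_{r-1}<1$ (see Chapter 2 of \cite{SK}). Then take conditionally independent spins, where the mean of $\sigma_i^\ell$ for $\alpha^\ell=(n_1,\ldots,n_r)$ is
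\begin{equation}\label{rstep}
f(\omega,\omega^i,\omega^i_{n_1},\omega^i_{n_1n_2},\ldots,\omega^i_{n_1\ldots n_r}).
\end{equation}
Here $f:[0,1]^{r+2}\to[-1,1]$, and its arguments are i.i.d.\ uniform and independent of the cascade and the sampled leaves. For $r=1$ this is the ansatz proved in \cite{1RSB}.

For a general overlap distribution, we call $\Gamma$ \emph{reproducible} if there are a random variable $\omega$, with values in a Polish space and independent of $R$, and measurable functions $\Phi_n$ such that, for every finite $A$,
\begin{equation}\label{repro}
\M(A)=\Phi_{|A|}(\omega,R^A)\quad\mbox{almost surely.}
\end{equation}
The functions $\Phi_n(\omega,\cdot)$ are understood to be symmetric, that is, invariant under relabeling of the replicas. Our main result is the following.

\begin{theorem}\label{Th1}
Consider the diluted $p$-spin model. If $h=0$, every asymptotic Gibbs measure with $\mu(\{0\})=0$ is reproducible. If $h\neq0$, every asymptotic Gibbs measure is reproducible and satisfies $R_{1,2}\geq e^{-\lambda p}\tanh^2h$ almost surely.
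\end{theorem}

Most of the proof does not depend on the form of the clauses.

\begin{theorem}\label{Th2}
Suppose that each of the following has positive probability:
\begin{enumerate}
\item[\rm(A)] $\theta$ is not a sum of functions of one spin each;
\item[\rm(B)] $\sum_{\eps\in\{-1,+1\}^p}\eps_1\exp\bigl(\theta(\eps)+h(\eps_2+\cdots+\eps_p)\bigr)\neq0$.
\end{enumerate}
Then every asymptotic Gibbs measure is reproducible.
\end{theorem}

These conditions hold for random $K$-sat with any $K\geq2$, $\beta>0$ and $h$. They also hold for $\theta=J\sigma_1\cdots\sigma_p$ with $h\neq0$ and any coupling $J$ that is not almost surely zero.

Let us relate (\ref{repro}) to (\ref{rstep}). Let $T$ be an exchangeable ultrametric array with entries in $[0,1]$ that satisfies (GG) with $T$ in place of $R$ and $T^k$ in place of $S^k$, and let $\omega$ be independent of $T$. Suppose that, given $(\omega,T)$, the sequences $(\sigma_i^\ell)_{\ell\geq1}$ are i.i.d.\ over $i$, and $\sigma_i^A$ has mean $\Phi_{|A|}(\omega,T^A)$ for some symmetric functions $\Phi_n$. We call a spin law obtained in this way \emph{hierarchical}. By de Finetti's theorem for the sites, a reproducible measure has a hierarchical spin law with $T=R$.

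\begin{proposition}\label{Prop}
A hierarchical law in which $T_{1,2}$ takes $r+1$ values is an $r$-step law. The hierarchical laws are exactly the weak limits of finite-step laws.
\end{proposition}

Thus Theorem \ref{Th1} contains the main theorem of \cite{1RSB}. It leaves out the case $h=0$, $\mu(\{0\})>0$, which was also exceptional there, and we do not know whether (\ref{repro}) always holds in this case. We prove that the sites are still conditionally independent above every positive value of the overlap (Theorem \ref{Th4} below), and that the ansatz holds in the following form.

\begin{theorem}\label{Th3}
Consider the diluted $p$-spin model with $h=0$. One can add an external field $h_N\to0$ and a perturbation as above so that every limiting spin law is hierarchical and satisfies {\rm(GG)} and {\rm(CE)} with $h=0$.
\end{theorem}

We do not discretize the overlap in the proof of Theorems \ref{Th1} and \ref{Th2}. In Section \ref{Sec2} we show that an exact one-step picture holds at the point where two replicas separate, so that the change of density used in \cite{1RSB} is available there. In Section \ref{Sec3} we iterate the cavity equations and continue them analytically to arbitrary Ising models on finite trees. These trees take over the role of the extra clauses in \cite{rRSB,MPF}. In Section \ref{Sec4} we extract from them an identity of the Ghirlanda-Guerra type for the spins at one site. In Section \ref{Sec5} we use it in an induction which, as in \cite{MPF}, runs over the number of replicas. Theorems \ref{Th1} and \ref{Th2} are proved in Section \ref{Sec6}, and the other two statements in Section \ref{Sec7}.

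\section{Properties of branch points}\label{Sec2}

In this section we do not assume symmetry between sites. For $z\in[0,1)$, a \emph{cascade of index $z$} is the law of an exchangeable sequence $(\sigma^\ell)$ in $\Sigma$ whose overlaps exist, belong to $[0,1]$, are ultrametric and satisfy
\begin{equation}\label{GGz}
\p(R_{1,k+1}\in\cdot\mid S^k)=\frac1{k-z}\Bigl(\mu+\sum_{\ell=2}^k\delta_{R_{1,\ell}}\Bigr),\qquad k\geq1,
\end{equation}
for some measure $\mu$ of mass $1-z$. We denote its de Finetti measure by $\Gamma$ and put $\zeta(q)=z+\mu([0,q])$ and $\zeta(q-)=z+\mu([0,q))$. An asymptotic Gibbs measure gives a cascade of index $0$. The next lemma is a form of the hierarchical exchangeability of \cite{HEPS}; a related conditional independence is used in \cite{Potts}.

\begin{lemma}\label{Lurn}
Fix $m\geq1$ and let $x_b=(R_{a,b})_{a\leq m}$ for $b>m$. Let $w(R^m,\cdot)$ be $m-z$ times the law of $x_{m+1}$ given $R^m$. Then, for $k\geq m$,
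\begin{equation}\label{urn}
\p(x_{k+1}\in\cdot\mid S^k)=\frac1{k-z}\Bigl(w(R^m,\cdot)+\sum_{b=m+1}^k\delta_{x_b}\Bigr).
\end{equation}
Moreover, the law of $S^k$ given $R$ depends only on $R^k$.
\end{lemma}
\textbf{Proof.} By (\ref{GGz}), the two sides of (\ref{urn}) have the same one-dimensional marginals. Both are carried by the vectors $x$ that extend $R^m$ ultrametrically. On this set, for $r\leq r'$, the intersection of $\{x_a>r\}$ and $\{x_{a'}>r'\}$ is the second set if $a=a'$ or $R_{a,a'}>r$, and is empty otherwise. So these sets form a generating $\pi$-system, and the marginals determine the law. This proves (\ref{urn}). With $m=k$, it shows that the law of $R^{k+1}$ given $S^k$ depends only on $R^k$. Iterating this gives the last claim.\qed

By exchangeability, the last claim applies to any tuple of distinct replicas, including a tuple chosen as a function of $R$.

Consider a replica $a\leq k$ and a level $q$. The replicas in $[k]$ whose overlap with $a$ is at least $q$, together with $a$, split into classes within which the overlaps exceed $q$. If there are $j$ classes then, by (\ref{GGz}), replica $k+1$ joins a given class $C$, or starts a new class, with the respective probabilities
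\begin{equation}\label{CRP}
\frac{|C|-\zeta(q)}{k-z},\qquad \frac{j\zeta(q)-\zeta(q-)}{k-z}.
\end{equation}
If it joins $C$, its overlaps with the replicas outside $C$ are forced by ultrametricity. Its overlaps with the members of $C$ then obey (\ref{GGz}) inside $C$, with index $\zeta(q)$ and measure $\mu|_{(q,1]}$. If it does not join $C$, the marginals of its overlaps do not involve $R^C$. Since marginals determine joint laws, we obtain the following by sampling one replica at a time.

\begin{enumerate}
\item[(P)] Follow a family of disjoint classes, each from the time when it has one member. Given their levels, their sets of members and all overlaps that are not internal to them, their internal overlap arrays are independent. The array of a class of level $q$ is generated by (\ref{GGz}) with index $\zeta(q)$ and measure $\mu|_{(q,1]}$.
\end{enumerate}

Now let $q=R_{1,2}$ and $\zeta=\zeta(q)$, which is almost surely positive. The \emph{branch point} of replicas $1$ and $2$ consists of the set $B=\{1\}\cup\{\ell:R_{1,\ell}\geq q\}$ and its classes $C_1\ni1$, $C_2\ni2$, $C_3,\ldots$ of level $q$, listed in order of appearance. By (\ref{CRP}) and the conditional Borel-Cantelli lemma, there are infinitely many classes, even when $q$ is not an atom of $\mu$. They are all singletons if $\zeta=1$ and all infinite if $\zeta<1$. Let $Z_\alpha=(\sigma^\ell)_{\ell\in C_\alpha}$, listed in increasing order of $\ell$. Let $\OO$ be the $\sigma$-algebra generated by $q$, the sets $C_\alpha$ and $(\sigma^\ell,R_{1,\ell})_{\ell\notin B}$.

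If $\zeta<1$, the class $C_\alpha$ corresponds to the cluster of configurations whose overlap with a member of $C_\alpha$ exceeds $q$. Let $V_\alpha$ be the $\Gamma$-measure of this cluster and let $\gamma_\alpha$ be $\Gamma$ conditioned on it. Then $V_\alpha$ is the frequency of $C_\alpha$, and $\gamma_\alpha$ is the limiting empirical measure of $Z_\alpha$.

\begin{lemma}\label{Lbranch}
The empirical distribution of $(Z_\alpha)$ converges to a random law $\nu_{1,2}$. Define $\nu_{a,b}$ in the same way for any two replicas.
\begin{enumerate}
\item[\rm(a)] Given $\OO$ and $\nu_{1,2}$, the $Z_\alpha$ are i.i.d.\ with law $\nu_{1,2}$. If $\zeta<1$, then $\nu_{1,2}$ is a cascade of index $\zeta$.
\item[\rm(b)] The law of $(S^k,(\nu_{a,b})_{a<b\leq k})$ given $R$ depends only on $R^k$.
\item[\rm(c)] Let $f$ and $Y$ be bounded measurable functions of a probability measure on $\Sigma$, with $\inf Y>0$. Let $\E$ and $\gamma$ denote the expectation and the de Finetti measure under $\nu_{1,2}$. Almost surely on $\{\zeta<1\}$,
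\begin{equation}\label{tilt}
\lim_{\delta\downarrow0}\frac{\sum_\alpha f(\gamma_\alpha)\Ind(V_\alpha Y(\gamma_\alpha)>\delta)}{\sum_\alpha \Ind(V_\alpha Y(\gamma_\alpha)>\delta)}=\frac{\E f(\gamma)Y(\gamma)^\zeta}{\E Y(\gamma)^\zeta}.
\end{equation}
\end{enumerate}
\end{lemma}
\textbf{Proof.} (a) By (P), the arrays $R^{C_\alpha}$ are i.i.d.\ given $q$, the sets $C_\alpha$ and the overlaps within $\{1\}\cup B^c$. The overlap between different classes is $q$, and the overlap between $\ell\notin B$ and any member of $B$ is $R_{1,\ell}$. Lemma \ref{Lurn} therefore shows that $(Z_\alpha)$ is exchangeable given $\OO$, and de Finetti's theorem gives $\nu_{1,2}$ and the first claim.

Let $\zeta<1$. The array $R^{C_1}$ is exchangeable given $q$, since by (P) its first $k-1$ indices have the law of $R^{\{1,3,\ldots,k\}}$ given $q$ and $\{3,\ldots,k\}\subseteq C_1$. By Lemma \ref{Lurn}, $Z_1$ is then exchangeable given $q,Z_2,Z_3,\ldots$. By the same lemma, conditioning on these variables and on the spins of the first $k$ members of $C_1$ does not change the rule (P) for the overlaps of the next member. Since $\nu_{1,2}$ is the law of $Z_1$ given $q,Z_2,Z_3,\ldots$, it is a cascade of index $\zeta$.

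(b) At the branch points of all pairs in $[k]$, consider the classes that do not meet $[k]$. They are disjoint, and the overlaps between them and with $[k]$ are determined by $R^k$. By (P), their internal arrays are independent given $R^k$. A bounded function $X$ of $(S^k,(\nu_{a,b}))$ can be computed from $S^k$ and the spins in these classes, even after any finite number of classes is discarded. By Lemma \ref{Lurn}, $\e(X\mid R)$ is thus a function of $R^k$ and the remaining internal arrays. Kolmogorov's zero-one law, applied given $R^k$, shows that it is a function of $R^k$.

(c) By (\ref{CRP}), membership in $\bigcup_{\alpha\geq3}C_\alpha$ follows a P\'olya urn, so this set has positive frequency. It is partitioned by the Chinese restaurant process with parameters $\zeta$ and $2\zeta-\zeta(q-)>0$. The frequencies of this process sum to one, and the $n$th largest is asymptotic to a positive random multiple of $n^{-1/\zeta}$ (Sections 3.2 and 3.3 of \cite{Pitman}). Hence $N(\delta)=\#\{\alpha:V_\alpha>\delta\}$ satisfies $N(\delta/y)/N(\delta)\to y^\zeta$ for all $y>0$. The weights are $\OO$-measurable. So, if $Y$ takes finitely many values, (a) and the law of large numbers give
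$$
\frac1{N(\delta)}\sum_\alpha f(\gamma_\alpha)\Ind(V_\alpha Y(\gamma_\alpha)>\delta)\to\E f(\gamma)Y(\gamma)^\zeta .
$$
For general $Y$, take $f\geq0$ and approximate $Y$ uniformly from above and below.\qed

Since the frequencies sum to one, the clusters exhaust, up to a $\Gamma$-null set, the configurations whose overlap with $\sigma^1$ is at least $q$. So (\ref{tilt}) with $Y=1$ expresses $\nu_{1,2}$ in terms of $(\Gamma,\sigma^1,\sigma^2)$ when $\zeta<1$. Note also that a branch point of the sequence $Z_1$ is a branch point of the original sequence. Thus a property that holds almost surely at all branch points above the level $q$ also holds almost surely at the branch points of a sample from $\nu_{1,2}$.

\section{Cavity equations at a branch point}\label{Sec3}

From now on, $\Gamma$ is an asymptotic Gibbs measure and we are in one of two cases. In the \emph{first case}, (A) and (B) hold and we call every branch point admissible. In the \emph{second case}, the model is the diluted $p$-spin model with $h=0$, and we call a branch point admissible if its level $q$ is positive.

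Let $\cS_i$ be the $\sigma$-algebra generated by the spins of all replicas at the sites other than $i$. All overlaps are $\cS_i$-measurable. We write $\E$ and $\PP$ for expectation and probability under $\nu=\nu_{1,2}$; inside them, replicas and overlaps refer to a sequence with law $\nu$. We say that $\nu$ has the property $(\mathrm I_n)$ if
\begin{equation}\label{In}
\E(\sigma_i^A\mid\cS_i)=\E(\sigma_i^A\mid R^A)=:K_i^\nu(R^A)\quad\mbox{for all $i$ and all $|A|\leq n$.}
\end{equation}
When $\zeta=1$, the law $\nu$ describes a single configuration, and $(\mathrm I_n)$ means $(\mathrm I_1)$. Sections \ref{Sec3}--\ref{Sec5} are devoted to the following.

\begin{theorem}\label{Th4}
Almost surely, $(\mathrm I_n)$ holds for all $n$ at every admissible branch point.
\end{theorem}

The first step is the analogue of Lemma 1 in \cite{1RSB}. Let $m_i=m_i(\nu)=\E\sigma_i^1$.

\begin{lemma}\label{L1}
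Almost surely, $\nu_{1,2}$ has the property $(\mathrm I_1)$ and, if $q>0$, infinitely many $m_i$ are nonzero.
\end{lemma}
\textbf{Proof.} Let $F$ be a function of finitely many spins at sites in a finite set $D$, and let $\bar F=F-\E F$. By Lemma \ref{Lbranch}(a), for $i\notin D$,
$$
\e(\E\sigma_i^1\bar F)^2=\e\,\sigma_i^1\sigma_i^2\bar F(Z_1)\bar F(Z_2).
$$
By the symmetry between sites, the right side does not depend on $i\notin D$. Averaging over $i$ turns it into $\e R_{1,2}\bar F(Z_1)\bar F(Z_2)$, which is zero because $R_{1,2}$ is $\OO$-measurable. This proves $(\mathrm I_1)$. Conditioning the definition of $R_{1,2}$ on $\OO$ and $\nu_{1,2}$ gives $q=\lim N^{-1}\sum_{i\leq N}m_i^2$, and the second claim follows.\qed

Until the end of Section \ref{Sec5}, we fix $m\geq1$, set $n=m+1$, and assume that $(\mathrm I_m)$ holds almost surely at admissible branch points. We consider an admissible branch point with $\zeta<1$ and write $\la\cdot\ra$ for the average with respect to $\gamma$. Take $k\geq n$ and a finite set of sites $D$, and let
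$$
\TT=\sigma\bigl(R^k,(\sigma_j^\ell)_{j\in D,\ell\leq k}\bigr).
$$
Let $W(\eps,\sigma)$ depend on $\eps=\pm1$ and on finitely many sites outside $D$, and suppose that $\bar W=W(+1,\cdot)+W(-1,\cdot)$ is positive. For $j=0$ and $j=m$, define
\begin{equation}\label{Lj}
L_j(W)=\E\Bigl(\la\bar W\ra^{\zeta-k}\prod_{\ell\leq j}W(+1,\sigma^\ell)\prod_{j<\ell\leq k}\bar W(\sigma^\ell)\Bigm|\TT\Bigr).
\end{equation}
We call $W$ \emph{good} if $L_m(W)/L_0(W)$ is a function of $R^m$. For a fixed set of sites, this ratio is a real-analytic map from the open set $\{\bar W>0\}$ into $L^\infty(\nu)$, and the functions of $R^m$ form a closed subspace. Goodness is therefore preserved by limits and by analytic continuation within $\{\bar W>0\}$.

A \emph{network} is a finite rooted tree with a real field $u_v$ at each vertex and a real coupling $J_{vv'}$ on each edge. Each vertex carries either a free spin or the spin $\sigma_i$ of a site outside $D$. No site is used twice, and the root is free. The associated function $W(\eps,\sigma)$ is the sum of $\exp(\sum u_v\eps_v+\sum J_{vv'}\eps_v\eps_{v'})$ over the free spins, with the root fixed at $\eps$.

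\begin{lemma}\label{Lnet}
Almost surely, for all $k$ and $D$, every network is good.
\end{lemma}
\textbf{Proof.} \emph{Step 1: trees of clauses.} Define a \emph{clause tree} like a network, except that the edges are replaced by clauses, each joining a vertex to $p-1$ children, the free spins have the field $h$, and the sites have no field. The clauses are taken from the support $\Theta$ of the law of $\theta$. We first show that clause trees are good.

Call a random measure \emph{dominated} if its law is absolutely continuous with respect to that of $\Gamma$. Consider two operations: inserting a free spin with field $h$; and reweighting by an independent clause on $p$ distinct sites, of which $p-1$ are then erased. Each operation turns $\Gamma$ into a dominated measure. For the first, condition on $\pi(\lambda p)=0$ in (CE). For the second, represent the retained site by (CE); the operation replaces $\pi(\lambda p)$ by $\pi(\lambda p)+1$, whose law is absolutely continuous with respect to the Poisson law. Consequently, both operations map dominated measures to dominated measures.

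Take a clause tree with independent random clauses. Let $\Gamma^W$ be obtained by normalizing $W(\eps,\sigma)\Gamma(d\sigma)$, erasing the sites of the tree and listing $\eps$ first. It is dominated, since we can insert all free spins and then add the clauses starting from the leaves. Changing finitely many sites does not affect overlaps, so $\Gamma^W$ has the same clusters as $\Gamma$. At our branch point their weights are proportional to $V_\alpha\int\bar W\,d\gamma_\alpha$, and their conditional measures are $\gamma_\alpha^W$.

Apply (\ref{tilt}) to $\Gamma^W$ with $Y=1$, which is allowed by domination, and to $\Gamma$ with $Y=\la\bar W\ra$. We find that the corresponding law $\nu^W$ is that of a sample from $\gamma^W$, where the law of $\gamma$ is reweighted by $\la\bar W\ra^\zeta$. Hence
$$
\nu^W(\eps^1=\cdots=\eps^m=+1\mid\TT)=L_m(W)/L_0(W).
$$
By domination, $\nu^W$ has the property $(\mathrm I_m)$, so $W$ is good. There are countably many choices of $k$, $D$, the tree and its sites. By Fubini's theorem and continuity, almost surely all clause trees are good.

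\smallskip
\emph{Step 2: arbitrary fields.} We claim that a clause tree remains good when arbitrary fields $u_v$ are added at its vertices.

In the first case, let $\mathcal U$ be the set of fields that can be induced at a vertex by hanging from it clauses and subtrees with only free spins. It is closed under addition and, by (B), contains some $u\neq0$. By (A) and the symmetry of the law of $\theta$, there is $\theta\in\Theta$ for which $\theta(+1,\cdot)-\theta(-1,\cdot)$ is not constant. If its last $p-1$ spins have the fields $h+k_ju$ with $k_j\in\N$, it induces on the first spin the field $\frac12\log(P_+(x)/P_-(x))$, where
$$
P_\pm(x)=\sum_{\eps_2,\ldots,\eps_p}e^{\theta(\pm1,\eps_2,\ldots,\eps_p)}\prod_{j:\,\eps_j=+1}x_j,\qquad x_j=e^{2(h+k_ju)}.
$$
These induced fields are bounded. There are infinitely many of them, for otherwise a finite product of nonzero polynomials $P_+-cP_-$ would vanish on a product of infinite sets. So $\mathcal U$ has an accumulation point. By Step 1 the claim holds when all $u_v\in\mathcal U$, and we continue analytically in one field at a time.

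In the second case, choose vertices $v_1,\ldots,v_r$, with repetitions allowed. Attach to $v_j$ a new clause whose children are unused sites outside $D$ with $m_i\neq0$; such sites exist by Lemma \ref{L1}. Up to a constant, its weight is $1+t_j\eps_{v_j}s_j$, where $s_j$ is the product of the spins of the children and $t_j\in(-1,1)$ is arbitrary. Consider a Taylor coefficient of (\ref{Lj}) at $t=0$ of degree at most one in each $t_j$. Once the averages $\la\cdot\ra$ that contain new sites are written with additional replicas, every new site occurs at most once in each term. By $(\mathrm I_1)$, we may replace $s_j$ by the product $\bar s_j\neq0$ of the corresponding $m_i$. Since $1+t\eps\bar s$ and $e^{t\eps\bar s}$ agree to first order,
$$
\partial_{t_1}\cdots\partial_{t_r}\frac{L_m}{L_0}\Big|_{t=0}
=\bar s_1\cdots\bar s_r\;\partial_{u_{v_1}}\cdots\partial_{u_{v_r}}\frac{L_m}{L_0}\Big|_{u=0},
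$$
where the right side refers to the original tree with added fields. By Step 1, the left side is a function of $R^m$. So are, therefore, all Taylor coefficients in $u$, and the claim follows by analyticity.

\smallskip
\emph{Step 3: arbitrary couplings.} In both cases (A) holds. So, for some $\theta\in\Theta$ and some values of its last $p-2$ arguments, $\sum_{\eps_1,\eps_2}\eps_1\eps_2\theta(\eps)\neq0$. Make these $p-2$ arguments free spins with large fields of the appropriate signs, and sum over them. Up to fields and a constant factor, this gives an edge with a coupling $J_0\neq0$. Two such edges in series, with total field $u$ at the free middle vertex, give the coupling
$$
\frac14\log\Bigl(1+\frac{\sinh^2(2J_0)}{\cosh^2u}\Bigr),
$$
which fills an interval as $u$ varies. By Step 2, all networks with couplings in this interval are good. Analytic continuation in the couplings finishes the proof.\qed

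\section{An identity for one additional replica}\label{Sec4}

Let $\eta_i=(1+\sigma_i)/2$. A \emph{read-once polynomial} is a function $\rho(\sigma)$ built from the $\eta_i$ by two operations: $\rho\mapsto a+b\rho$ with real $a,b$, and the product of two expressions that use disjoint sets of sites. We write $\rho^A=\prod_{\ell\in A}\rho(\sigma^\ell)$. For a function $\Psi$ of $n$ replicas, let
$$
\Delta\Psi=(k-\zeta)\Psi(\sigma^1,\ldots,\sigma^m,\sigma^{k+1})-\sum_{b=n}^k\Psi(\sigma^1,\ldots,\sigma^m,\sigma^b).
$$
By a \emph{test function} we mean a bounded $\TT$-measurable $F$ with $\E(F\mid R^k)=0$. Multiplying a test function by a bounded function of $R^k$ gives another test function.

\begin{lemma}\label{Lrho}
If $F$ is a test function and $\rho$ is a read-once polynomial in sites outside $D$, then $\E F\Delta\rho^{[n]}=0$.
\end{lemma}
\textbf{Proof.} The identity is polynomial in the coefficients $a,b$ of a given expression for $\rho$, so we may assume that they are positive. Every positive $2\times2$ matrix has the form $c\exp(u\eps+u'\eps'+J\eps\eps')$. By Lemma \ref{Lnet} and continuity, we may thus place arbitrary nonnegative matrices on the edges of a network, as long as $\bar W>0$.

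View the partition function of a subtree as a pair $(W(+1),W(-1))$. A leaf carrying the site $i$ gives $(\eta_i,1-\eta_i)$, which one edge turns into $(\eta_i,1)$. An edge can turn $(\rho,1)$ into $(a+b\rho,1)$, and a free vertex multiplies pairs coordinatewise. Therefore $W=(y\rho,1)$ is good for all $y>0$. By $(\mathrm I_1)$, $\E(\rho(\sigma^\ell)\mid\TT)$ is the constant $\E\rho$. Expanding (\ref{Lj}) in $y$ gives
\begin{align*}
L_0(W)&=1+y\,\zeta\,\E\rho+O(y^2),\\
y^{-m}L_m(W)&=\E(\rho^{[m]}\mid\TT)-y\,\E(\Delta\rho^{[n]}\mid\TT)+O(y^2).
\end{align*}
The ratio is a function of $R^m$ for every $y$. Its first two coefficients show that $\E(\Delta\rho^{[n]}\mid\TT)$ is a function of $R^m$, which proves the lemma.\qed

Next we show that read-once polynomials can reproduce any symmetric function of the overlaps. The \emph{type} of an ultrametric matrix is its equivalence class under relabeling. Let $\cP_j$ be the space of bounded measurable symmetric functions $\phi$ of ultrametric matrices of size $j$ with the following property: for every finite set of sites $I$, the variable $\phi(R^j)$ lies in the closed linear span in $L^1(\nu)$ of the $\rho^{[j]}$, where $\rho$ is read-once and avoids $I$.

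\begin{lemma}\label{Ltotal}
For every $j$, the space $\cP_j$ contains all bounded measurable symmetric functions.
\end{lemma}
\textbf{Proof.} The space $\cP_j$ contains the constants, and it is an algebra. Indeed, approximate one factor first, then approximate the other much more accurately using new sites, and use $\rho^{[j]}\tilde\rho^{[j]}=(\rho\tilde\rho)^{[j]}$. By the Stone-Weierstrass theorem and the density of continuous functions in $L^1$, it is enough to show that the continuous functions in $\cP_j$ separate types. This is trivial for $j=1$. For $j=2$ it holds because $R_{1,2}$ is a limit of averages of $\sigma_i^1\sigma_i^2$.

Let $j\geq3$ and argue by induction. The coefficient of $t^l$ in $(1+t\rho)^{[j]}$ is $\sum_{|A|=l}\rho^A$. Hence, for $l<j$ and $\phi\in\cP_l$, the function $Q\mapsto\sum_{|A|=l}\phi(Q^A)$ belongs to $\cP_j$. As $\phi$ ranges over continuous functions, these sums determine the number of proper subsets of $[j]$ of each type.

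These numbers determine the type of $Q$, by Kelly's argument for disconnected graphs \cite{Kelly}. They determine the smallest entry $q$ of $Q$. The relation $Q_{a,b}>q$ has at least two classes, so each class is a proper subset. A subset with all entries larger than $q$ lies in a single class. The number of such subsets of a given type is thus the number of classes of this type plus the number of copies inside larger classes. By downward induction on the size, we recover the number of classes of each type, and hence the type of $Q$.\qed

Fix a site $i\notin D$. Apply Lemma \ref{Lrho} to $\sigma_i\rho$, where $\rho$ avoids $D\cup\{i\}$, and use Lemma \ref{Ltotal}. For every test function $F$ and bounded measurable symmetric $\phi$, we get
\begin{equation}\label{key}
\E F\Delta\bigl(\phi(R^n)\,\sigma_i^{[n]}\bigr)=0.
\end{equation}
If $n\geq3$, a function of $R_{1,2}$ can be moved from $F$ into $\phi$. By a monotone class argument, (\ref{key}) then holds for every bounded measurable function $\phi(Q)$ of $Q_{1,2}$ and the type of $Q$.

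\section{Proof of Theorem \ref{Th4}}\label{Sec5}

We begin with a consequence of Lemma \ref{Lbranch}(a) that is valid in any cascade. If $\nu_{1,2}$ has the property $(\mathrm I_m)$, and a finite set $A\subseteq B$ meets each class in at most $m$ replicas, then
\begin{equation}\label{prod}
\e(\sigma_i^A\mid\OO,\nu_{1,2},\cS_i)=\prod_\alpha K_i^{\nu_{1,2}}(R^{A\cap C_\alpha})=:g_i(\nu_{1,2},R_{1,2},R^A).
\end{equation}
Indeed, the $Z_\alpha$ are conditionally independent, and we apply (\ref{In}) to each of them. We take versions of $K_i^\nu(Q)$ that are jointly measurable, symmetric and bounded by $1$.

We now work under $\nu$, which is a cascade of index $\zeta$. The notation $\nu_{a,b}$ will refer to the branch points of a sample from $\nu$. They are admissible, so they have the property $(\mathrm I_m)$. Our goal is to show that
\begin{equation}\label{goal}
\E F\sigma_i^{[n]}=0
\end{equation}
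for every test function with $|F|\leq1$. Splitting $F$ according to the first pair at which $R^n$ attains its minimum and relabeling, we may assume that $F=0$ unless $R_{1,2}=\min R^n$.

For $b\geq n$, let $Q_b=R^{[m]\cup\{b\}}$. This matrix of size $n$ consists of $R^m$ and the vector $x_b$ of Lemma \ref{Lurn}. Let $E$ be the set of ultrametric matrices $Q$ of size $n$ with $Q_{1,2}=\min Q$, which is no restriction when $n=2$. Define
$$
X_b=m_i(\nu_{1,b})^2\ \mbox{ if } n=2,\qquad X_b=g_i(\nu_{1,2},R_{1,2},Q_b)\ \mbox{ if } n\geq3.
$$
On $\{Q_b\in E\}$, the set $[m]\cup\{b\}$ meets at least two classes of the branch point used in this definition. By (\ref{prod}), on this event,
\begin{equation}\label{XB}
\E(\sigma_i^{[m]\cup\{b\}}\mid\cS_i)=\E(X_b\mid\cS_i).
\end{equation}
Also, $X_b=X_n$ whenever $x_b=x_n$.

We claim that, for every $\delta>0$, the types can be measurably colored with countably many colors so that
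\begin{equation}\label{color}
\E(|X_b-X_n|\mid R)\leq\delta\quad\mbox{whenever $Q_b,Q_n\in E$ have the same color.}
\end{equation}
Let $n=2$ and put $\kappa(R_{1,2})=\E(\sigma_i^1\sigma_i^2\mid R)$. The quantity $m_i(\nu_{1,b})$ is the limiting average of $\sigma_i^\ell$ over the first members $\ell$ of the classes of the branch point. Computing second moments of these averages by Lemma \ref{Lurn}, we obtain
$$
\E\bigl((m_i(\nu_{1,b})-m_i(\nu_{1,2}))^2\mid R\bigr)=\kappa(R_{1,b})+\kappa(R_{1,2})-2\kappa(\min(R_{1,b},R_{1,2})).
$$
This is at most $|\kappa(R_{1,b})-\kappa(R_{1,2})|$, so the color $\lfloor4\kappa/\delta^2\rfloor$ works.

Let $n\geq3$. By Lemma \ref{Lbranch}(b), the law of $\nu_{1,2}$ given $R$ is a kernel $\Lambda_{R_{1,2}}$. Choose a sequence $(f_j)$ of bounded functions of $\nu_{1,2}$ that is dense in $L^1$ of every probability measure, for instance the rational simple functions over a countable generating algebra. Color $Q$ by the first $j$ for which $f_j$ is within $\delta/2$ of $g_i(\cdot,\min Q,Q)$ in $L^1(\Lambda_{\min Q})$. This gives (\ref{color}).

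Let $U$ be the set of matrices in $E$ of one color. Put $I_b=\Ind(Q_b\in U)$ and
$$
w_U=w\bigl(R^m,\{x:(R^m,x)\in U\}\bigr)=(m-\zeta)\,\PP(I_n=1\mid R^m).
$$
Use (\ref{key}) with $\phi$ the indicator of $U$ and with the test function $FI_n$ multiplied by an arbitrary bounded function of $R^m$. By (\ref{XB}),
\begin{equation}\label{zero}
\E\Bigl(FI_n\Bigl[(k-\zeta)I_{k+1}X_{k+1}-\sum_{b=n}^kI_bX_b\Bigr]\Bigm|R^m\Bigr)=0.
\end{equation}
Replace every $X_b$ here by $X_n$. By Lemma \ref{Lbranch}(b), the rule (\ref{urn}) remains valid when we also condition on $\nu_{1,2}$. The conditional mean of $(k-\zeta)I_{k+1}-\sum_{b=n}^kI_b$ is then $w_U$, so the left side of (\ref{zero}) becomes $w_U\,\E(FI_nX_n\mid R^m)$.

To bound the error in this replacement, use (\ref{color}), exchangeability and (\ref{urn}). For $b>n$,
\begin{align*}
\E(I_nI_b|X_b-X_n|\mid R^m)&\leq\delta\,\PP(I_n=I_{n+1}=1,\ x_{n+1}\neq x_n\mid R^m)\\
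&\leq\delta\,\frac{w_U}{n-\zeta}\,\PP(I_n=1\mid R^m).
\end{align*}
The absolute values of the coefficients in (\ref{zero}) add up to at most $2k$, and $n-\zeta\geq1$. Dividing by $w_U$, we get
$$
|\E(FI_nX_n\mid R^m)|\leq2k\delta\,\PP(I_n=1\mid R^m),
$$
which is also true when $w_U=0$. Taking expectations, summing over the colors and using (\ref{XB}) gives $|\E F\sigma_i^{[n]}|\leq2k\delta$. Since $\delta$ is arbitrary, (\ref{goal}) follows.

By (\ref{goal}) and Lemma \ref{Lurn}, $\E(\sigma_i^{[n]}\mid\TT)=\E(\sigma_i^{[n]}\mid R^k)=\E(\sigma_i^{[n]}\mid R^n)$. As $k\to\infty$ and $D$ increases to $\N\setminus\{i\}$, the $\sigma$-algebras $\TT$ increase to $\cS_i$. This proves $(\mathrm I_n)$ and completes the induction.\qed

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}\label{Sec6}

We return to the original replicas. Under the assumptions of either theorem, all branch points are almost surely admissible. Suppose that a finite set $A$ is contained in the set $B$ of the branch point of $1$ and $\ell$. By Theorem \ref{Th4} and (\ref{prod}), the variables $\sigma_i^A-g_i(\nu_{1,\ell},R_{1,\ell},R^A)$, $i\geq1$, are bounded martingale differences on this event. Hence, on this event,
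\begin{equation}\label{multi}
\M(A)=G_{|A|}(\nu_{1,\ell},R_{1,\ell},R^A),\quad\mbox{where }\ G_{|A|}=\limsup_{N\to\infty}\frac1N\sum_{i\leq N}g_i .
\end{equation}
Let $q_*$ be the smallest point of the support of $\mu$. If $q_*$ is an atom, let $\ell$ be the first index with $R_{1,\ell}=q_*$ and set $\omega=\nu_{1,\ell}$. By Lemma \ref{Lbranch}(b), $\omega$ is independent of $R$, and (\ref{multi}) is (\ref{repro}).

Suppose that $q_*$ is not an atom. Let $\ell_j$ be the first index with $R_{1,\ell_j}<q_*+1/j$, and let
$$
Y_j=(\nu_{1,\ell_{j'}},R_{1,\ell_{j'}})_{j'\geq j}.
$$
Then $\ell_j\to\infty$ almost surely. By (GG), the first overlap $R_{1,\ell}$ to fall into a previously unvisited set has the law $\mu$ conditioned on this set, whatever the past. So, on $\{\ell_j>k\}$, the law of $(R_{1,\ell_{j'}})_{j'\geq j}$ given $R^k$ equals its unconditional law. This sequence determines all overlaps among $1,\ell_j,\ell_{j+1},\ldots$. By Lemma \ref{Lbranch}(b), it follows that
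\begin{equation}\label{indep}
\p(Y_j\in\cdot\mid R^k)=\p(Y_j\in\cdot)\quad\mbox{on }\{\ell_j>k\}.
\end{equation}
Define
$$
\omega_n(Q)=\limsup_{j\to\infty}G_n(\nu_{1,\ell_j},R_{1,\ell_j},Q),
$$
regard $\omega_n$ as an element of $L^1$ of the law of $R^n$, and let $\omega=(\omega_n)_{n\geq1}$. This is a function of $Y_j$ for every $j$. Letting $j\to\infty$ in (\ref{indep}) shows that $\omega$ is independent of each $R^k$, and hence of $R$.

Choose a jointly measurable symmetric $\Phi_n$ such that $\Phi_n(\omega,\cdot)$ is a representative of $\omega_n$. For $A\subseteq[k]$, (\ref{multi}) gives $\M(A)=\omega_{|A|}(R^A)$. By (\ref{indep}) and Fubini's theorem, this equals $\Phi_{|A|}(\omega,R^A)$ almost surely on $\{\ell_j>k\}$. Letting $j\to\infty$ proves (\ref{repro}).

It remains to bound the overlap from below. By the symmetry between sites and Lemma \ref{Lbranch}(a), for any bounded $\psi\geq0$,
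$$
\e\,\psi(R_{1,2})R_{1,2}=\e\,\psi(R_{1,2})\,m_1(\nu_{1,2})^2\geq e^{-\lambda p}\tanh^2h\ \e\,\psi(R_{1,2}).
$$
For the inequality, we used (CE) and kept only the event $\pi(\lambda p)=0$, on which the first spin is independent of the others and has mean $\tanh h$. Since $\psi$ is arbitrary, $R_{1,2}\geq e^{-\lambda p}\tanh^2h$ almost surely.\qed

\section{Proof of Proposition \ref{Prop} and Theorem \ref{Th3}}\label{Sec7}

We use two known facts. First, for each probability measure $\mu$ on $[0,1]$ there is a unique law of an array $T$ as in the definition of hierarchical laws with $T_{1,2}\sim\mu$. If $\mu$ is supported on $t_0<\cdots<t_r$, it is the law of $(t_{\alpha^\ell\wedge\alpha^{\ell'}})$ for the Ruelle cascade with $\zeta_j=\mu([0,t_j])$, where $\alpha\wedge\alpha'$ is the depth of the last common ancestor (Chapter 2 of \cite{SK}). Second, consider a random array with values in a Borel space, indexed by the leaves $\N^d$ of the infinitary tree, whose law is invariant under the automorphisms of the tree. It can be realized as a fixed function of i.i.d.\ uniform variables attached to the vertices on the path from the root to each leaf \cite{AP}.

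An ultrametric matrix is described by a \emph{shape}, which is a rooted tree with labeled leaves whose internal vertices $v$ have at least two children, and by levels $t_v$ that increase strictly away from the root. When replica $k+1$ is added, it creates a new vertex at an available level with intensity $\mu(dt)/k$, or becomes a new child of an existing vertex with the positive probability in (\ref{CRP}). Hence, on each shape, the law of $T^n$ has a positive bounded density with respect to $\prod_v\mu(dt_v)$ restricted to increasing levels.

\medskip\noindent
\textbf{Proof of Proposition \ref{Prop}.} Suppose that $T_{1,2}$ takes the values $t_0<\cdots<t_r$. Every ultrametric matrix with these entries has positive probability. So, for almost every $\omega$, the functions $\Phi_n(\omega,\cdot)$ define a consistent law of spins $(s_\alpha)_{\alpha\in\N^{r+1}}$ at one site, where distinct leaves are assigned the entry $t_{\alpha\wedge\alpha'}$. Apply the second fact to the array $(\omega,s_\alpha)$. Since $\omega$ is common to all leaves, it is a function of the root variable, and the root variable can in turn be generated from $\omega$ and an independent uniform variable. Generating $\omega$ itself from a uniform variable and integrating over the variable at depth $r+1$ gives (\ref{rstep}).

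Now take any hierarchical law. Its moments are
\begin{equation}\label{moments}
\e\prod_i\sigma_i^{A_i}=\e\prod_i\Phi_{|A_i|}(\omega,T^{A_i}).
\end{equation}
Let $I_0<\cdots<I_r$ be the intervals of positive $\mu$-measure in a dyadic partition of $[0,1]$, and let $\bar T$ be the corresponding discretization of $T$. Give each vertex of depth $j\leq r$ in the tree with leaves $\N^{r+1}$ an independent level with law $\mu(\cdot\mid I_j)$. Because the above density is positive, the functions $\Phi_n(\omega,\cdot)$ almost surely define a consistent law of spins for these levels. Averaging over the levels gives functions $\bar\Phi_n$, which together with $\bar T$ define an $r$-step law.

If the distinct entries of $T^n$ lie in distinct intervals, then $\bar\Phi_n(\omega,\bar T^n)$ is the average of $\Phi_n(\omega,\cdot)$, with respect to $\prod_v\mu(dt_v)$, over the box containing the levels of $T^n$. By martingale convergence, $\bar\Phi_n(\omega,\bar T^n)\to\Phi_n(\omega,T^n)$ almost surely as the partition is refined. By (\ref{moments}), the spin laws converge.

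Conversely, let $T$ have uniform marginals. An $r$-step law is hierarchical with respect to this $T$, with the following functions $\Phi_n$. On $[0,1]^{r+1}$, let $\mathcal F_t$ be generated by the coordinates $u_0,\ldots,u_j$, where $j$ is the first index with $t\leq\zeta_j$ and $\zeta_r=1$. For fixed $\omega$ and a fixed shape, put $Y_v=f(\omega,u_0,\ldots,u_r)$ at the leaves and
$$
Y_v=\prod_{c\ \mathrm{child\ of}\ v}\e(Y_c\mid\mathcal F_{t_v})
$$
at the internal vertices. Then $\Phi_n(\omega,\cdot)$ is the mean of $Y_v$ at the root.

We now use a martingale energy bound; an estimate of this kind also plays a role in \cite{OAI}. Let $\bar t=\lfloor Lt\rfloor/L$. By the orthogonality of martingale increments, for $|Y|\leq1$,
$$
\int_0^1\|\e(Y\mid\mathcal F_t)-\e(Y\mid\mathcal F_{\bar t})\|_2^2\,dt\leq\frac1L.
$$
The variable $Y_c$ does not depend on the level of its parent. By induction on the shape, rounding all levels therefore changes $\Phi_n(\omega,\cdot)$ by at most $C_nL^{-1/2}$ in $L^1$ of the law of $T^n$. The rounded functions form a bounded subset of a finite-dimensional space. So all the functions $\Phi_n(\omega,\cdot)$, for all finite-step laws, lie in one compact set $\mathcal K_n\subseteq L^1$.

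Given a convergent sequence of finite-step laws, pass to a subsequence along which the random elements $(\Phi_n(\omega,\cdot))_{n\geq1}$ of $\prod_n\mathcal K_n$ converge in distribution, and take the limit as the new $\omega$. Symmetry and the linear inequalities that make the $\Phi_n$ moments of a probability measure are preserved, and (\ref{moments}) passes to the limit. Hence the limiting law is hierarchical.\qed

\noindent
\textbf{Proof of Theorem \ref{Th3}.} Let $P_{N,j}$ be the spin law of the perturbed system of size $N$ with external field $1/j$, and let $\mathcal C_j$ be the set of its limit points as $N\to\infty$. By Theorem \ref{Th1}, the laws in $\mathcal C_j$ are hierarchical. Fix a metric for weak convergence. By compactness, we can choose $N_j\uparrow\infty$ such that, for $N\geq N_j$, the law $P_{N,j}$ is within $1/j$ of $\mathcal C_j$ and the perturbation changes the free energy per spin by at most $1/j$.

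For $N_j\leq N<N_{j+1}$, use this system, so that $h_N=1/j$. Its free energy per spin differs from the original one by at most $2/j$. Every limiting spin law is a limit of elements of $\mathcal C_j$ with $j\to\infty$, so it is hierarchical by Proposition \ref{Prop}. Finally, (GG) is equivalent to a family of polynomial identities between spin moments, and the moments of the measure constructed in (CE) are jointly continuous in $h$ and the spin law. Both properties therefore hold in the limit, with $h=0$.\qed

\end{document}
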